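\documentclass{amsart}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{subsection}
\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\N}{\mathbb N}
\newcommand{\V}{\mathbb V}\newcommand{\bv}{\mathbf v}
\newcommand{\bi}{\mathbf i}\newcommand{\bj}{\mathbf j}
\newcommand{\A}{\mathcal A}\newcommand{\B}{\mathcal B}\newcommand{\F}{\mathcal F}
\newcommand{\mm}{\mathsf m}
\newcommand{\lmod}{\text{-}\mathsf{mod}}\newcommand{\lqgr}{\text{-}\mathsf{qgr}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\Coh}{\mathsf{Coh}}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\add}{add}

\begin{document}

\title{Shift functors and Nakajima quiver varieties}
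\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be the Nakajima variety of an arbitrary quiver, with its standard stability condition, and let $\A_\lambda$ be its quantization at a complex parameter $\lambda$. We write down two sets of hyperplanes $\Sigma$ and $\Sigma'$, both indexed by roots, and prove:
\begin{itemize}
\item Beilinson--Bernstein localization holds for $\A_\lambda$ whenever $\lambda\notin\Sigma\cup\Sigma'$;
\item for a dominant weight, the shift bimodules give strict Morita contexts when $\lambda\notin\Sigma\cup\Sigma'$, and fail to do so when $\lambda\in\Sigma$.
\end{itemize}
The criterion is exact when $\Sigma'\subseteq\Sigma$, which is so for all Dynkin and extended Dynkin quivers and for many wild ones. The proof identifies the dimension of a finite dimensional simple module, at any parameter, with a multidegree attached to the canonical basis of a second quiver.
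\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{}
Gordon and Stafford \cite{GS} showed that the spherical rational Cherednik algebra of type $A$ is a noncommutative Hilbert scheme. Their argument has two halves. First, for an explicit range of parameters the shift bimodules are Morita equivalences, so they assemble into a $\Z$-algebra with the same modules. Second, the associated graded $\Z$-algebra is the homogeneous coordinate ring of the Hilbert scheme. They expected an extension to wreath products, and noted that for other Weyl groups the first half was available only for large parameters.

The natural setting for this question is that of quiver varieties. There the second half follows from flatness of the moment map. This paper is about the first half, for all quivers.

\subsection{}\label{setup}
Let $Q$ be a finite quiver with vertex set $I$, loops allowed, and let $v,w\in\N^I$. Form $Q^w$ by adding a vertex $\infty$ and $w_i$ arrows $i\to\infty$, and put $\bv=v+e_\infty$. Let $X$ be Nakajima's variety for $(v,w)$ and the stability condition $\theta=(1,\dots,1)$. We assume that $X\ne\emptyset$ and that all $v_i>0$. Call $\bv$ \emph{dominant} if $(\bv,e_i)\le0$ for all $i\in I$, where $(\ ,\ )$ is the Cartan form of $Q^w$.

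For $\lambda\in\C^I$, quantum Hamiltonian reduction gives an algebra $A_\lambda$ and a sheaf of algebras $\A_\lambda$ on $X$. For $\lambda'\in\lambda+\Z^I$ it also gives an $(A_{\lambda'},A_\lambda)$-bimodule $B(\lambda',\lambda)$; see \eqref{modules}. We say that the \emph{shift from $\lambda$ to $\lambda'$ is strict} if $B(\lambda',\lambda)$ and $B(\lambda,\lambda')$ form a strict Morita context. The analogue of the Gordon--Stafford $\Z$-algebra is
\[
B=\bigoplus_{i\ge j\ge0}B(\lambda+i\theta,\lambda+j\theta).
\]
\emph{Localization holds} at $\lambda$ if taking global sections is an equivalence $\Coh\A_\lambda\to\Gamma(\A_\lambda)\lmod$.

\subsection{}
Localization always holds at $\lambda+m\theta$ for $m\gg0$ \cite{BPW}, but this gives no information about a given $\lambda$. Bezrukavnikov and Losev \cite{BL}, and in greater generality Losev \cite[\S1.3]{Lo3}, conjectured that the only obstructions are those visible on slices with a one-dimensional parameter space. This is known for Hilbert schemes \cite{GS,KR}, for Gieseker varieties \cite{Lo1}, and for quivers of finite and affine type $A$ \cite{Lo3}. The proof in \cite{Lo3} uses a torus with finitely many fixed points, which most quiver varieties do not have. McGerty and Nevins \cite{MN} give a general sufficient condition for global sections to be exact, but not for them to be faithful.

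\subsection{}\label{sigma}
For $0\le\alpha\le v$ put
\[
d_\lambda(\alpha)=\lambda\cdot\alpha+\tfrac12(\alpha,\bv-\alpha).
\]
A \emph{wall} is a pair $(\alpha,k)$, where $\alpha$ is a positive root of $Q$ and $k\ge1$, such that $\bv-k\alpha$ is a root of $Q^w$, and $k=1$ if $\alpha$ is imaginary. Define
\begin{align*}
\Sigma&=\{\lambda: d_\lambda(k\alpha)\in k\Z_{<0}\text{ for some wall }(\alpha,k)\},\\
\Sigma'&=\{\lambda: d_\lambda(\beta)\in\Z_{\le-2}\text{ for some positive real root $\beta$ with }2\beta\le v\}.
\end{align*}
The hyperplanes in $\Sigma$ are the obstructions coming from one-parameter slices.

\subsection{Main Theorem}\label{main}
{\it
\begin{enumerate}
\item If $\lambda\notin\Sigma\cup\Sigma'$, then localization holds at $\lambda$.
\item Suppose that $\bv$ is dominant and $\lambda\notin\Sigma\cup\Sigma'$. Then the shift from $\lambda+i\theta$ to $\lambda+(i+1)\theta$ is strict for all $i\ge0$, the algebra $A_\lambda$ has finite global dimension, and
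\[
A_\lambda\lmod\simeq B\lqgr,\qquad \gr B\lqgr\simeq\Coh X.
\]
\item Suppose that $\bv$ is dominant and $\lambda\in\Sigma$. Then one of these shifts is not strict.
\end{enumerate}}

\subsection{Corollary}\label{cor}
{\it Let $\bv$ be dominant, and suppose that $\bv-\beta$ is a root for every positive real root $\beta$ with $2\beta\le v$. Then all the shifts in Theorem~\ref{main}(2) are strict if and only if $\lambda\notin\Sigma$. The hypothesis on $\beta$ holds in each of the following cases:
\begin{enumerate}
\item[(a)] $Q$ is Dynkin or extended Dynkin;
\item[(b)] every vertex with $v_i\ge2$ carries a loop;
\item[(c)] $v\le w$.
\end{enumerate}}

For the Jordan quiver with $v=n$ and $w=1$, put $c=\lambda-\frac12$. Then $\Sigma$ consists of the numbers $c=-a/k$ with $a\ge1$ and $1\le k\le n$. By \cite{GGS}, this is the setting of \cite{GS}. For an extended Dynkin quiver with $v=n\delta$ and $w=e_0$, the $A_\lambda$ are the spherical symplectic reflection algebras of wreath products, and we obtain the exact range in all types, including $D$ and $E$.

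\subsection{}
Theorem~\ref{main} falls short of the full conjecture in two ways. It treats only the standard stability condition, and it leaves the set $\Sigma'\smallsetminus\Sigma$ undecided. The hypothesis of Corollary~\ref{cor} can fail: take a chain of three vertices whose first edge is triple, with $v=(2,4,2)$, $w=e_1$ and $\beta=e_1$. The main obstacle to going further is hypothesis (a) of Theorem~\ref{nonvan}. Without it, that theorem becomes a saturation statement in the manner of \cite{DW}, which we have not been able to prove.

\subsection{}
If localization fails, then on some slice there is a simple equivariant $D$-module with finite multiplicities that has invariants at $\lambda+m\theta$ but none at $\lambda$. To exclude this we need to know all such modules, and their invariants, when $\lambda$ is not integral. Theorem~\ref{endo} shows that, up to a positive constant, the dimensions of these invariants agree with those of an element of Lusztig's canonical basis for a second quiver, at an \emph{integral} parameter. We then express the latter dimension as a multidegree and show that it is positive.

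The second quiver is suggested by the algebra generated by integral real roots in \cite{BL}, and its role resembles that of the integral Weyl group in Soergel's theory of category $\mathcal O$. For loop-free quivers and integral parameters, the classification involved is a conjecture of Lusztig, on which see \cite{He,Fa}; we do not use those papers. Lemma~\ref{bounded} is an elementary substitute for the long wall-crossing argument of \cite{BL}. The proof of Proposition~\ref{induced} borrows Vogan's idea of an extremal $K$-type.

\subsection{}
Section~\ref{s2} collects facts about roots, reductions and slices. Section~\ref{s3} decomposes modules with finite multiplicities into indivisible pieces, and Section~\ref{s4} compares them with the canonical basis. The nonvanishing theorem is proved in Section~\ref{s5}, and Theorem~\ref{main} is deduced in Section~\ref{s6}.

\section{Quantized quiver varieties}\label{s2}

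\subsection{}\label{roots}
In this section we fix notation and record the results that we quote. The Cartan form of a quiver is $(\alpha,\beta)=2\sum\alpha_i\beta_i-\sum_a(\alpha_{ta}\beta_{ha}+\alpha_{ha}\beta_{ta})$. Roots are taken in the sense of Kac, and are positive unless we say otherwise. They are the roots of a generalised Kac--Moody algebra \cite{Bo}, so strings in the direction of a real root are unbroken. Moreover:
\begin{equation}\label{sum}
\text{if $\alpha,\beta$ are roots with $(\alpha,\beta)<0$, then $\alpha+\beta$ is a root.}
\end{equation}
Indeed, if one of them is real, use the string. If both are imaginary, conjugate $\alpha+\beta$ into the fundamental region.

Let $R_\alpha$ be the representation space of dimension $\alpha$, with group $G_\alpha=\prod GL(\alpha_i)$ and moment map $\mm$ on $T^*R_\alpha$. Points of $\mm^{-1}(0)$ are modules over the preprojective algebra $\Pi$. For two such modules, \cite{CB1} gives
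\begin{equation}\label{cb}
\dim\Hom(V,V')+\dim\Hom(V',V)-\dim\Ext^1(V,V')=(\underline{\dim}\,V,\underline{\dim}\,V').
\end{equation}
The nilpotent modules form an isotropic subvariety. If there are no loops, its quotient stack has pure dimension $-\frac12(\alpha,\alpha)$ \cite{Lu2}. Finally, suppose that $\alpha_j=1$. Then $\alpha$ is a root if and only if some $\Pi$-module of dimension $\alpha$ has no nonzero submodule vanishing at $j$ \cite[\S1]{CB2}.

\subsection{}\label{transport}
Let $\beta_1,\dots,\beta_s$ be roots with $(\beta_j,\beta_l)\le0$ for $j\ne l$. Let $Q'$ be the loop-free quiver with $-(\beta_j,\beta_l)$ edges between $j$ and $l$, and write $\bar\alpha=\sum\alpha_j\beta_j$.

\begin{lem}
Let $u\in\N^s$, and suppose that $\beta_j$ is real whenever $u_j\ge2$. If $0\le\alpha\le u$, then $(\bar\alpha,\bar u-\bar\alpha)=(\alpha,u-\alpha)$. If $\alpha$ is also a root of $Q'$, then $\bar\alpha$ is a root.
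\end{lem}

\begin{proof}
Diagonal terms enter $(\alpha,u-\alpha)$ only when $u_j\ge2$, which gives the first claim. For the second, use induction, and choose $j$ such that $\alpha-e_j$ is a root. If $\alpha_j=1$, then $(\alpha-e_j,e_j)<0$ and \eqref{sum} applies. Otherwise $\beta_j$ is real. Let $\alpha_0$ be the bottom of the $e_j$-string through $\alpha$. Then $(\bar\alpha_0,\beta_j)=(\alpha_0,e_j)$, so $\bar\alpha$ lies on the string from $\bar\alpha_0$ to its reflection in $\beta_j$.
\end{proof}

\subsection{}\label{modules}
Let $D=D(R_\alpha)$, with the Bernstein filtration, and let $G=G_\alpha$. Write $\Phi:\mathfrak g\to D$ for the symmetrised comoment map, which does not depend on the orientation. Identify $\lambda$ with $\sum\lambda_i\operatorname{tr}_i$. A \emph{$\lambda$-module} is a finitely generated $D$-module $M$ on which $\Phi-\lambda$ integrates to $G$. This notion depends only on $\lambda$ modulo integral vectors. For a representation $E$ of $G$, let $(M\otimes E)[\lambda]$ be the space of invariants for this action. Since $\Phi$ kills the scalars, $M[\lambda]=0$ unless $\lambda\cdot\alpha=0$. The characteristic variety $\Ch M$ lies in $\mm^{-1}(0)$.

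Apply this to $(Q^w,\bv)$, extending $\lambda$ and $\theta$ to $\infty$ by $\lambda\cdot\bv=\theta\cdot\bv=0$. The functor $M\mapsto M[\lambda]$ is represented by the projective object $P_\lambda=D/D(\Phi-\lambda)(\mathfrak g)$. We set
\[
A_\lambda=P_\lambda[\lambda],\qquad B(\lambda',\lambda)=P_\lambda[\lambda'],\qquad J(\lambda',\lambda)=B(\lambda',\lambda)B(\lambda,\lambda')\subseteq A_{\lambda'}.
\]
Thus $J(\lambda',\lambda)=A_{\lambda'}$ if and only if $P_{\lambda'}\in\add P_\lambda$. The shift is strict if and only if $\add P_{\lambda'}=\add P_\lambda$. A $\Pi$-module is $\theta$-semistable if and only if it has no nonzero submodule vanishing at $\infty$.

\subsection{}\label{sheaves}
We use the following facts from \cite[Sections 2 and 4]{BL} and \cite[Section 5]{BPW}.
\begin{enumerate}
\item Microlocalization is an exact functor $\pi$ from $\lambda$-modules to $\Coh\A_\lambda$, and $\pi P_\lambda=\A_\lambda$.
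\item $\Coh\A_\lambda$ has finite homological dimension, and $H^i(X,\A_\lambda)=0$ for $i>0$.
\item For $m\gg0$, the object $\pi P_{\lambda+m\theta}$ is a projective generator.
\item If $\mm$ is flat, then $A_\lambda=\Gamma(\A_\lambda)$, and $\gr B(\lambda+\chi,\lambda)$ is the space of semi-invariants of weight $\chi$ on $\mm^{-1}(0)$.
\end{enumerate}
If $\bv$ is dominant, then $\mm$ is flat. For $\bv$ in the fundamental region this is \cite{Su}. Otherwise $\infty$ is attached by a single arrow to a vertex of dimension one. We delete $\infty$, use that vertex in its place, and repeat.

\subsection{Slices}\label{slices}
Let $x=\bigoplus S_l^{\hat v_l}$ be a semisimple point of $\mm^{-1}(\zeta)$, where $\zeta\in\C^I$, and put $\sigma_l=\underline{\dim}\,S_l$. The $\sigma_l$ are roots \cite{CB2}. The slice at $x$ is described by the quiver with Cartan matrix $(\sigma_l,\sigma_{l'})$ and dimension vector $\hat v$. We discard the trivial summand of its representation space. In other words, we delete the loops at vertices with $\hat v_l=1$ and make the other loops traceless. Call the result $\hat Q$. Its parameters are $\hat\lambda_l=\lambda\cdot\sigma_l$ and $\hat\theta_l=\theta\cdot\sigma_l$.

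The quantum slice theorem identifies the Rees algebra of $A_\lambda$, completed at $x$, with that of $\hat A_{\hat\lambda}$, up to a Weyl algebra factor. The identification is compatible with the bimodules and their products, and holds in families over $\lambda$. See \cite[Sections 2 and 3]{BL} and \cite[Section 2]{Lo3}. In particular, if $J(\lambda',\lambda)\ne A_{\lambda'}$, then there is a point $x\in\mm^{-1}(0)$ for which $\hat A_{\hat\lambda'}/\hat J$ is nonzero and finite dimensional. One takes $x$ general in a component of the associated variety.

\section{Admissible modules}\label{s3}

\subsection{}\label{adm}
The aim of this section is to decompose the $D$-modules that arise from \eqref{slices}. Fix a quiver, and an integer $n_i\ge2$ for each vertex carrying a loop. All loops are traceless, and all dimension vectors satisfy $\alpha_i\in\{0,n_i\}$ at these vertices. Fix also a class $\bar\mu$ of complex weights modulo integral ones. By a \emph{module of dimension $\alpha$} we mean a $\lambda$-module on $R_\alpha$, where $\lambda+\frac12(\alpha,-)\in\bar\mu$. For any orientation, these are the $D$-modules on the stack $R_\alpha/G_\alpha$ with twist $\bar\mu$. Complexes and $\Ext$ groups are taken on this stack.

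A module is \emph{admissible} if its $G_\alpha$-isotypic components are finite dimensional. Its characteristic variety then consists of nilpotent $\Pi$-modules, so it is holonomic. A simple admissible module for a product of two groups and spaces is an external product, because the same is true of finite dimensional simple modules over a tensor product of algebras. A nonzero module is never admissible if the representation space has a trivial summand, because a Weyl algebra has no finite dimensional modules.

\subsection{Induction and restriction}\label{indres}
Split the graded vector space as $V'\oplus V''$, with Levi subgroup $L$. Let $P$ be the stabiliser of $V'$, with unipotent radical $N$, and put $\B=G/P$. The space of linear generators of $D$ splits as $\V^-\oplus\V^0\oplus\V^+$, where $\V^+$ is a sum of spaces $V''_i\otimes V_j'^*$. Let $D^0$ be the Weyl algebra of $\V^0$. For an $L$-equivariant $D^0$-module $M^0$, set
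\[
\F(M^0)=(D/D\V^-)\otimes_{D^0}M^0,\qquad
\Ind M^0=R\Gamma\bigl(\B,\Omega^\bullet_\B\otimes\F(M^0)\bigr)[\dim\B].
\]
This is Lusztig's induction functor \cite[Chapter 9]{Lu3}: a smooth pullback to the stack of short exact sequences, followed by a proper direct image. It is independent of the orientation. If no looped vertex is split, we write $M'*M''=\Ind(M'\boxtimes M'')$. This product is associative. Up to shift, the right adjoint of $\Ind$ is given by the Koszul complex
\[
\Res M=\Lambda^\bullet(\V^-)^*\otimes M.
\]

\begin{lem}
If $M$ is admissible, then so is each $H^q(\Res M)$. Hence $\Res M=0$ if a looped vertex is split.
\end{lem}

\begin{proof}
These modules are holonomic, and $N$ acts trivially on them. By Kostant's theorem, each $L$-type occurs in $H^*(N,E)$ for only one irreducible $G$-module $E$. So $R\Gamma(N,\Res M)$ has finite dimensional $L$-isotypic components. Now use the spectral sequence with $E_2^{pq}=H^p(N,\C)\otimes H^q(\Res M)$ and induction on $q$. If a looped vertex is split, then $\V^0$ has a trivial summand.
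\end{proof}

\subsection{Reflections}\label{reflect}
Call a module $M$ \emph{uniform} if there is a constant $c>0$ such that $\dim(M\otimes E)[\lambda]=c\dim E$ for every $E$ on which the scalars act with weight $\lambda\cdot\alpha$.

\begin{lem}
Let $i$ be a loop-free vertex with $\bar\mu_i\ne0$. There is an equivalence between the derived categories for $(\alpha,\bar\mu)$ and $(s_i\alpha,s_i\bar\mu)$. It commutes with products, and preserves admissible modules and uniform modules.
\end{lem}

\begin{proof}
Make $i$ a source, and let $V_i\to\tilde V_i$ be the sum of the outgoing maps. A point where this map is not injective is fixed by a copy of $\C^\times$ on which the twist is nontrivial. So all stalks and costalks vanish there. Our complexes therefore live on the open substack $\mathcal Y$ of injective maps, and the $!$ and $*$ extensions from $\mathcal Y$ agree.

Taking cokernels identifies $\mathcal Y$ with the stack of surjective maps for $s_i\alpha$, with $i$ a sink, and changes the twist to $s_i\bar\mu$. It also identifies the stacks of short exact sequences with outer terms in these open substacks. This gives the equivalence and its compatibility with products.

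Finally, $(M\otimes E)[\lambda]=R\Gamma(\mathcal Y,M\otimes E)$. Every vector bundle on $\mathcal Y$ of a given scalar weight has a finite resolution by bundles that come from representations of $G$ of that weight. Thus admissibility and uniformity can be read off from $\mathcal Y$ alone.
\end{proof}

\subsection{}\label{induced}
Let $\eta$ be a character of $G$ with $\eta\cdot\alpha=0$. Say that $\eta$ is \emph{remote} for $M$ if, for each $E$, we have $(M\otimes E)[\lambda+m\eta]=0$ for $m\gg0$. By finite generation of covariants, $\eta$ is remote if $\Ch M$ has no $\eta$-semistable point.

\begin{prop}
Let $M$ be a simple admissible module with a remote character. Then $M$ is a composition factor of the cohomology of some $M'*M''$, where $M'$ and $M''$ are simple admissible modules of nonzero dimension.
\end{prop}

\begin{proof}
Regard $M$ as a rational $G$-module. Among its highest weights, let $\nu_m$ be one closest to $m\eta$ in the standard norm. As $\eta$ is remote, $|\nu_m-m\eta|\to\infty$, while the sum of the coordinates of $\nu_m-m\eta$ is constant. After passing to a subsequence, we can therefore split the coordinates into a lower and an upper set, with all differences between the two sets tending to infinity. This defines a splitting $V'\oplus V''$.

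Fix a large $m$ and put $\nu=\nu_m$. Let $\gamma$ be a weight of $\Lambda^k\V^-$ with $k\ge1$. Then $\nu+\gamma$ is closer to $m\eta$ than $\nu$ is, so it is not a highest weight of $M$. Moreover, $\nu+\gamma$ is $G$-dominant whenever it is $L$-dominant. Let $E_\nu$ and $V_\nu$ be the irreducible modules of highest weight $\nu$ for $L$ and $G$. By the Borel--Weil theorem,
\[
R\Hom_G\bigl(R\Gamma(\B,E_\nu\otimes\Lambda^k\V^-),M\bigr)=
\begin{cases}\Hom_G(V_\nu,M)\ne0&\text{if }k=0,\\0&\text{if }k\ge1.\end{cases}
\]
Put $K=\Res M$, regarded as a complex of homogeneous sheaves on $\B$. By Serre duality, the display says that the projection $K\to K^0=M$ induces an isomorphism
\[
\mathbb H^{\dim\B}(\B,\omega_\B\otimes E_\nu^*\otimes K)^G\cong\Hom_G(V_\nu,M).
\]
Since $E_\nu^*\subseteq V_\nu^*$, the map
\begin{equation}\label{trace}
\mathbb H^{\dim\B}(\B,\omega_\B\otimes K)\longrightarrow H^{\dim\B}(\B,\omega_\B)\otimes M=M
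\end{equation}
is nonzero.

The counit $\Ind K[\dim\B]\to M$ is obtained from the counit $\F(K)\to M$ by integrating over $\B$, and the latter restricts on $K$ to the projection onto $K^0$. As $\omega_\B$ is the last term of the de Rham complex, \eqref{trace} factors through $H^{\dim\B}(\Ind K)$. So $M$ is a quotient of this module. Hence $M$ is a composition factor of $H^*(\Ind M^0)$ for some composition factor $M^0$ of $H^*(K)$. Lemma~\ref{indres} finishes the proof.
\end{proof}

\subsection{}\label{bounded}
The next lemma supplies remote characters.

\begin{lem}
Let $M$ be a simple admissible module whose dimension $\alpha$ has connected support and satisfies $(\alpha,e_i)\le0$ for all $i$. Then either $M$ has a remote character, or the support of $\alpha$ is one vertex with one loop.
\end{lem}

\begin{proof}
Write $\alpha=k\gamma$ with $\gamma$ indivisible. Choose $\eta$ that vanishes on $\alpha$, but on no dimension vector below $\alpha$ other than the multiples of $\gamma$. We may assume that $\Ch M$ has $\eta$-semistable points. Their GIT quotient $Y$ is projective, because they are nilpotent.

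\emph{Step 1: no component $Z$ of $\Ch M$ is contracted to a point of $Y$, except in the case of one vertex with one loop.} Suppose that $Z$ is contracted. Its general member then has fixed stable factors $E_1,\dots,E_s$, whose dimensions are multiples of $\gamma$. Consider its socle series in the category of semistable modules. Let $a_t\in\N^s$ be the vector of multiplicities in the $t$-th layer, and let $\alpha_t$ be the dimension of that layer. We add the layers one at a time and count extensions by \eqref{cb}. This gives
\[
\dim Z-\dim G\le-\sum_ta_t\cdot a_t+\sum_ta_t\cdot a_{t+1}-\sum_{t<t'}(\alpha_t,\alpha_{t'})
\le-1-\tfrac12(\alpha,\alpha)+\tfrac12(\gamma,\alpha).
\]
The second inequality holds because $\sum a_t\cdot a_t-\sum a_t\cdot a_{t+1}$ is a positive definite integral form and $(\gamma,\gamma)\le0$.

As $Z$ is Lagrangian, the left side equals $-\frac12(\alpha,\alpha)-\ell$, where $\ell$ is the number of loops in the support. So $\ell\ge1-\frac12(\gamma,\alpha)$. If the support is one vertex, this reads $\ell\ge1+k(\ell-1)$ with $k\ge2$, which forces $\ell=1$. Suppose that the support has several vertices. A vertex $i$ with $g\ge1$ loops has a neighbour, of dimension at least $k$. So it contributes at least $(g-1)\gamma_i\alpha_i+\frac12\alpha_i\ge g$ to $-\frac12(\gamma,\alpha)$. The other vertices contribute nonnegative amounts. Hence $-\frac12(\gamma,\alpha)\ge\ell$, a contradiction.

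\emph{Step 2: if no component is contracted, then $-\eta$ is remote.} By the purity theorem of Gabber and Kashiwara \cite[Appendix IV]{Bj}, $M$ has a good filtration for which the associated points of $\gr M$ are the generic points of $\Ch M$. The construction is canonical, so the filtration can be taken $G$-stable.

Fix $E$. The semi-invariants of weight $-m\eta$ in $\gr M\otimes E$ form a coherent sheaf $\mathcal G_m$ on $Y$. It has no closed associated point, by Step 1. The $\mathcal G_m$ are negative twists of finitely many such sheaves, so $H^0(Y,\mathcal G_m)=0$ for $m\gg0$. Since $M$ is simple, it embeds in the sections of its microlocalization over the semistable locus. A nonzero element of $(M\otimes E)[\lambda-m\eta]$ would therefore have a nonzero principal symbol in $H^0(Y,\mathcal G_m)$. So this space vanishes for $m\gg0$.
\end{proof}

\subsection{Atoms}\label{atoms}
An \emph{atom} is a simple admissible module that does not satisfy the conclusion of Proposition~\ref{induced}. By induction on dimension, every simple admissible module is a composition factor of the cohomology of a product of atoms.

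There are two basic atoms. The first is $\C$, in dimension $e_i$, where $i$ is loop-free and $\bar\mu_i=0$. The second lives at a vertex with one loop, so that $R=\mathfrak{sl}_n$. A simple admissible module there is supported on the nilpotent cone, since the invariant polynomials and the Euler operator preserve its finite dimensional isotypic components. It is cuspidal by Lemma~\ref{indres}. So it exists exactly when $\bar\mu_i$ has order $n$, and it is then the clean extension of a rank one local system on the regular orbit \cite{Lu1,Gu}. It is uniform with $c=1/n$, by \cite[Section 9]{CEE} or \cite[Theorem 1.2]{EKLS}.

\begin{prop}
Every atom is obtained from a basic atom by reflections as in Lemma~\ref{reflect}, each of which increases the dimension. Consequently an atom $L$ is determined by its dimension, it is uniform, its proper restrictions vanish, and $\Ext^*(L,L)=H^*(B\C^\times)$.
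\end{prop}

\begin{proof}
Let $L$ have dimension $\beta$. The support of $\beta$ is connected, since otherwise a general character has no semistable points and is remote. Suppose that the support is one vertex. If that vertex has loops, then $L$ is basic by Lemma~\ref{bounded}. If not, then $L$ is basic because the only module of dimension $ae_i$ is a summand of the $a$-th power of $\C$. So suppose that the support has several vertices. By Lemma~\ref{bounded} and Proposition~\ref{induced}, there is a loop-free vertex $i$ with $(\beta,e_i)>0$.

We claim that $\bar\mu_i\ne0$ for every such $i$. Suppose that $\bar\mu_i=0$, and make $i$ a source, so that $\dim\tilde V_i<2\beta_i$. If $V_i\to\tilde V_i$ is nowhere injective on the support of $L$, then every point of $\Ch L$ has the vertex simple $S_i$ as a submodule.

Otherwise, on the injective locus $L$ is pulled back from the Grassmannian of subspaces $U\subseteq\tilde V_i$ of dimension $\beta_i$, times the remaining arrows. Pull this module back to the vector bundle with fibre $\Hom(V_i,U)$, and take the direct image to $R_\beta$. The result has $L$ as a composition factor. Its Fourier transform in the arrows at $i$ is supported on maps $\tilde V_i\to V_i$ that kill some $U$, and these are not surjective. So every point of $\Ch L$ has $S_i$ as a quotient.

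In either case some character has no semistable point in $\Ch L$. This contradicts Proposition~\ref{induced} and proves the claim.

Thus we may reflect at $i$, obtaining an atom of smaller dimension, and use induction. The remaining assertions hold for basic atoms and are preserved by reflections. For the restrictions, note that by Lemma~\ref{indres} and adjunction they vanish if and only if $\Ext^*(M'*M'',L)=0$ for all admissible $M',M''$.
\end{proof}

\section{Comparison with the canonical basis}\label{s4}

\subsection{}\label{gram}
We keep the notation of Section~\ref{s3}, and show that products of atoms behave like Lusztig's complexes for another quiver. Let $L_1,\dots,L_s$ be distinct atoms, of dimensions $\beta_1,\dots,\beta_s$, and let $u\in\N^s$ have positive entries. We require that $\alpha=\sum u_j\beta_j$ is a dimension vector in the sense of \eqref{adm}. Thus, if $u_j\ge2$, the support of $\beta_j$ has no loops and $\beta_j$ is a real root. For a word $\bi=(i_1,\dots,i_r)$ of content $u$, put $L_\bi=L_{i_1}*\dots*L_{i_r}$.

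This complex is the direct image of a simple holonomic module under a projective map. By the decomposition and hard Lefschetz theorems \cite{Mo}, it is a sum of shifted simple modules. Writing $q$ for the shift, the multiplicities are invariant under $q\mapsto q^{-1}$. Put $\langle M,M'\rangle=\sum_kq^k\dim\Ext^k(M,M')$. For simple modules this lies in $\delta_{MM'}+q\N[[q]]$, and we extend it bilinearly.

\begin{lem}
We have
\begin{equation}\label{form}
\langle L_\bi,L_\bj\rangle=(1-q^2)^{-r}\sum_\tau q^{-\sum(\beta_{i_a},\beta_{i_b})},
\end{equation}
where $\tau$ runs over the permutations taking $\bi$ to $\bj$, and the inner sum is over the inversions $(a,b)$ of $\tau$. Moreover $(\beta_j,\beta_l)\le0$ for $j\ne l$.
\end{lem}

\begin{proof}
By adjunction, we must restrict $L_\bj$ to the Levi subgroup of $\bi$. Stratify the flag variety by relative position. This gives the usual filtration of a restriction of a product by products of restrictions, in which exchanging two factors costs a shift by their Cartan pairing. See \cite[9.2, 13.1]{Lu3} and \cite{FLX}; the argument does not depend on the sheaves.

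By Proposition~\ref{atoms}, only the terms that permute the atoms survive, and each contributes $H^*(B\C^\times)^{\otimes r}$. Exchanging equal atoms has even degree. So all terms have the same parity, there is no cancellation, and \eqref{form} follows.

In particular $L_j*L_l$ and $L_l*L_j$ have norm $(1-q^2)^{-2}$, so they are simple. Their pairing is $q^{-(\beta_j,\beta_l)}(1-q^2)^{-2}$, which must lie in $\N[[q]]$.
\end{proof}

\subsection{}\label{character}
Let $c_j$ be the constant of the uniform module $L_j$, and put $c=\prod c_j^{u_j}$.

\begin{lem}
Suppose that $\lambda+\frac12(\alpha,-)\in\bar\mu$ and $\lambda\cdot\alpha=0$. Then the Euler characteristic of $L_\bi[\lambda]$ is $c$ times the coefficient of $\prod_at_a^{\lambda\cdot\beta_{i_a}}$ in
\[
\prod_{a<b}\Bigl((t_a/t_b)^{1/2}-(t_b/t_a)^{1/2}\Bigr)^{(\beta_{i_a},\beta_{i_b})},
\]
expanded in the region $|t_1|\gg\dots\gg|t_r|$.
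\end{lem}

\begin{proof}
We compute the Euler characteristic of $((M'*M'')\otimes E)[\lambda]$ from \eqref{indres}. For the action of $\Phi(\mathfrak l)$, the module $\F(M'\boxtimes M'')$ is $M'\boxtimes M''$ tensored with $\operatorname{Sym}\V^+\otimes(\det\V^+)^{1/2}$. So each weight $z$ of $\V^+$ gives a factor $(z^{-1/2}-z^{1/2})^{-1}$.

Now let $z$ be a weight of $\bigoplus V_i''\otimes V_i'^*$. The de Rham complex gives a factor $1-z^{-1}$, the cohomology of $N$ gives $1-z$, and the shift gives $-1$. The product of these is $(z^{-1/2}-z^{1/2})^2$.

Altogether, the answer is the Euler characteristic of $(M'\boxtimes M''\otimes E\otimes\mathbf K)[\lambda]$. Here $\mathbf K$ is the product of $(z^{-1/2}-z^{1/2})^{(e_i,e_j)}$ over all $i,j$ and all weights $z$ of $V_i''\otimes V_j'^*$. Only finitely many terms of its expansion contribute, since the scalars act on each factor by a character. Iterate this formula. As each atom is uniform, all the torus variables belonging to the $a$-th atom may then be replaced by a single variable $t_a$.
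\end{proof}

\subsection{}\label{endo}
Let $Q'$ be the loop-free quiver with $-(\beta_j,\beta_l)$ edges between $j$ and $l$. For $Q'$ with the trivial twist, the products of basic atoms are Lusztig's complexes $F_\bi$. We call their simple summands \emph{canonical modules}. Each of these is a $\Z[q^{\pm1}]$-combination of the divided power versions of the $F_\bi$ \cite[Part II]{Lu3}.

\begin{thm}
Let $M$ be a simple admissible module of dimension $\alpha$. There are atoms $L_j$ and a vector $u$ as in \eqref{gram}, a canonical module $b$ of dimension $u$ for $Q'$, and a constant $c>0$, such that
\[
\dim M[\lambda]=c\dim b[\lambda'],\qquad\text{where }\lambda'_j=\lambda\cdot\beta_j.
\]
This holds for every $\lambda$ with $\lambda+\frac12(\alpha,-)\in\bar\mu$ and $\lambda\cdot\alpha=0$. For these $\lambda$, the weight $\lambda'+\frac12(u,-)$ is integral.
\end{thm}

\begin{proof}
By \eqref{atoms} and \eqref{gram}, $M$ is a summand of some $L_\bi$, up to shift. Formula \eqref{form} gives $\langle L_\bi,L_\bj\rangle=\langle F_\bi,F_\bj\rangle$. The form is anisotropic over $\mathbb Q(q)$, so $F_\bi\mapsto L_\bi$ extends to a linear isometry $\psi$.

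A repeated atom is a reflection of $\C$. Hence its $a$-th power is $[a]_q!$ times a simple module, just as for $F_j$. So, for a canonical module $b$, the class $\psi(b)$ is a combination of simple modules with coefficients in $\Z[q^{\pm1}]$, and these coefficients are invariant under $q\mapsto q^{-1}$. Its norm lies in $1+q\Z[[q]]$. As in \cite[14.2]{Lu3}, this forces $\psi(b)$ to be a simple module up to sign, and distinct $b$ give distinct simple modules. The signs are positive because the multiplicities in $F_\bi$ and $L_\bi$ are. Therefore $M=\psi(b)$ for some $b$.

Euler characteristics are obtained by putting $q=-1$. Lemma~\ref{character}, applied to both quivers, now gives the formula. Finally, the scalars act rationally on $L_j$, which says that $\lambda\cdot\beta_j+\frac12(\beta_j,\alpha-\beta_j)\in\Z$. This number is $\lambda'_j+\frac12(u,e_j)-1$.
\end{proof}

\section{Invariants of canonical modules}\label{s5}

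\subsection{}
In this section we show that the dimensions in Theorem~\ref{endo} are positive. The quiver has no loops, and $u$ is a dimension vector with full support and a distinguished vertex $\infty$, where $u_\infty=1$. Let $\mu=\lambda+\frac12(u,-)$ be integral, with $\lambda\cdot u=0$. Write $b\langle\mu\rangle=b[\lambda]$ and
\[
d(\alpha)=\lambda\cdot\alpha+\tfrac12(\alpha,u-\alpha)=\mu\cdot\alpha-\tfrac12(\alpha,\alpha).
\]
Thus $d(u)=0$. Lemma~\ref{character} can be rewritten as
\begin{equation}\label{residue}
\chi(F_\bi\langle\mu\rangle)=\res\Bigl(\prod_at_a^{-\mu_{i_a}}\,\Delta_\bi(t)\Bigr),\qquad
\Delta_\bi(t)=\prod_{a<b}(t_a-t_b)^{(e_{i_a},e_{i_b})}.
\end{equation}
Here $\res$ is the coefficient of $\prod t_a^{-1}$ in the expansion for $|t_1|\gg\dots\gg|t_r|$.

\subsection{Theorem}\label{nonvan}
{\it Let $b$ be a canonical module such that some point of $\Ch b$ has socle $S_\infty$. Assume that:
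\begin{enumerate}
\item[(a)] $\mu_j\ge0$ whenever $u_j\ge2$;
\item[(b)] $d(k\gamma)\ge0$ whenever $\gamma$ and $u-k\gamma$ are roots with $\gamma_\infty=0$, and either $k=1$ or $\gamma$ is simple.
\end{enumerate}
Then $b\langle\mu\rangle\ne0$.}

\medskip
The proof occupies the rest of the section. We may assume that $u\ne e_\infty$. Let $Z$ be a component of $\Ch b$ whose general member $V$ has socle $S_\infty$. Every nonzero submodule of $V$ has this socle too, so its dimension is a root by \eqref{roots}. Put
\[
T=\{\infty\}\cup\{j:\mu_j<0\},\qquad p_j=-\mu_j\ \ (j\in T),\qquad |p|=\sum_{j\in T}p_j.
\]
By (a), $u_j=1$ for all $j\in T$.

\subsection{}\label{quot}
For $J\subseteq T$, let $V^J$ be the largest submodule of $V$ that vanishes on $J$. Put $V_J=V/V^J$, and let $\beta_J$ be its dimension.

\begin{lem}
{\rm(1)} $V$ is generated by $\mu_j$ general vectors at each vertex $j\notin T$.

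{\rm(2)} $d(\beta_J)\ge0$ for all $J\subseteq T$.

{\rm(3)} As $V$ varies in $Z$, the modules $V_J$ fill a substack of dimension $-\frac12(\beta_J,\beta_J)$.
\end{lem}

\begin{proof}
(1) Suppose that $k=\dim\Hom(V,S_j)\ge1$. Then $j\ne\infty$, since $V$ is indecomposable. The vector $u-ke_j$ is the dimension of a submodule, so it is a root. By (b), $k(\mu_j-k)\ge0$, that is, $\mu_j\ge k$. The claim follows because $V$ is nilpotent.

(2) If $\infty\in J$, then $V_J=V$ and $d(\beta_J)=0$. Otherwise, adding the elements of $J$ one at a time filters $V_J$. Each nonzero layer has socle $S_j$ for some $j\in J$, so its dimension is a root. No other layer involves that vertex $j$, because $u_j=1$. Hence there are no homomorphisms between distinct layers. By \eqref{cb}, their Cartan pairings are $-\dim\Ext^1\le0$.

Join two layers if their pairing is negative. Then $V_J$ is a direct sum over the connected components of this graph. By \eqref{sum}, the dimension $\gamma$ of each summand is a root. Also $u-\gamma$ is the dimension of a nonzero submodule of $V$, so $d(\gamma)\ge0$ by (b). The vectors $\gamma$ are mutually orthogonal, so $d(\beta_J)=\sum d(\gamma)\ge0$.

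(3) We have $\Hom(V^J,V_J)=0$. By \eqref{cb}, the stack of extensions of $V_J$ by $V^J$ has dimension $-(\beta_J,u-\beta_J)$. The families of submodules and of quotients have dimensions at most $-\frac12(u-\beta_J,u-\beta_J)$ and $-\frac12(\beta_J,\beta_J)$. These three numbers add up to $-\frac12(u,u)=\dim Z/G$, so both bounds are attained.
\end{proof}

\subsection{}\label{family}
Consider pairs $(V,\iota)$, where $V\in Z$ is general and $\iota$ is a general system of generators as in Lemma~\ref{quot}(1). These pairs have no automorphisms. Their isomorphism classes form an irreducible variety $Y$ of dimension
\[
-\tfrac12(u,u)+\sum_{j\notin T}\mu_ju_j=|p|.
\]
By Lemma~\ref{quot}(3), the induced pairs $(V_J,\iota)$ form a variety $Y_J$ of dimension $d(\beta_J)+\sum_{j\in T}p_j(\beta_J)_j$. Take $J=T\smallsetminus\{\infty\}$. Since $\dim Y\ge\dim Y_J$, we find that $p_\infty\ge0$. So all the $p_j$ are nonnegative, and Lemma~\ref{quot}(2) gives
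\begin{equation}\label{polymat}
\dim Y_J\ge\sum_{j\in J}p_j\qquad\text{for all }J\subseteq T.
\end{equation}

For $j\in T$, evaluate on $\iota$ all paths of bounded length that end in the line $V_j$. This defines a map from $Y$ to a projective space $\mathbb P_j$. The points obtained for $j\in J$ determine $(V_J,\iota)$: a combination of paths kills the generators of $V_J$ if and only if all its continuations to $J$ do. Hence $Y$ embeds in $\prod_{j\in T}\mathbb P_j$, and its projection to $\prod_{j\in J}\mathbb P_j$ is $Y_J$. By \cite[Theorem A]{CCLMZ}, the inequalities \eqref{polymat} are exactly the condition for the multidegree of $\overline Y$ of type $p$ to be positive.

\subsection{Proof of Theorem~\ref{nonvan}}
It remains to compare this multidegree with $\dim b\langle\mu\rangle$. Add a vertex $0$ of dimension one, with $\mu_j$ arrows $0\to j$ for each $j\notin T$. Put $\tilde b=b*F_0$. This is the external product of $b$ with the polynomial functions in the new arrows $\iota$. So $\Ch\tilde b$ consists of all pairs $(V,\iota)$ with $V\in\Ch b$.

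For $m\in\N^T$, let $H_m=\tilde b\langle\tilde\mu\rangle$. Here $\tilde\mu_j=-m_j$ for $j\in T$, and $\tilde\mu_j=0$ at the other old vertices, while $\tilde\mu_0$ is fixed by the condition on the scalars. Apply \eqref{residue} to $F_\bi*F_0$, and put $t_0=1$ by homogeneity. The result is an integral over large circles, so we may substitute $t_a=1+x_a$. We obtain
\[
\chi\bigl((F_\bi*F_0)\langle\tilde\mu\rangle\bigr)=\res\Bigl(\prod_{i_a\in T}(1+x_a)^{m_{i_a}}\prod_{i_a\notin T}x_a^{-\mu_{i_a}}\,\Delta_\bi(x)\Bigr).
\]
Expand the binomials and use \eqref{residue} again. By linearity,
\begin{equation}\label{hilb}
\dim H_m=\sum_{p'\in\N^T,\ |p'|=|p|}\ \prod_{j\in T}\binom{m_j}{p'_j}\,\dim b\langle\mu(p')\rangle,
\end{equation}
where $\mu(p')$ is $\mu$ with its entries on $T$ replaced by $-p'$. Thus the Hilbert polynomial of $\bigoplus H_m$ has degree at most $|p|$, and its mixed multiplicity of type $p$ is $\dim b\langle\mu\rangle$.

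The module $\gr\bigoplus H_m$ is finitely generated over the ring of semi-invariants with weights in $\N^T$. By \cite{LP}, this ring is generated by traces of cycles, which act nilpotently on the module, and by paths from $0$ to $T$. So the module defines a coherent sheaf on $\prod_{j\in T}\mathbb P_j$. A general pair $(V,\iota)$ with $V\in Z$ is stable and has trivial stabiliser. Therefore the support of this sheaf contains $Y$, which has dimension $|p|$. It follows that $\dim b\langle\mu\rangle$ is at least the multidegree of $\overline Y$ of type $p$. This is positive by \eqref{family}. \qed

\section{The main theorem}\label{s6}

\subsection{}\label{key}
We return to the notation of \eqref{setup}. Parts (1) and (2) of Theorem~\ref{main} will follow from the next result.

\begin{prop}
If $\lambda\notin\Sigma\cup\Sigma'$, then $P_{\lambda+m\theta}\in\add P_\lambda$ for all $m\gg0$.
\end{prop}

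\begin{proof}
Suppose that this fails for some large $m$. By \eqref{slices}, on some slice $\hat Q$ there is a finite dimensional simple $\hat A_{\hat\lambda+m\hat\theta}$-module that is killed by $\hat J$. It has the form $M[\hat\lambda+m\hat\theta]$ for a simple $\hat\lambda$-module $M$. If $M[\hat\lambda]$ were nonzero it would generate $M$, and $\hat J$ would act nontrivially. So
\[
M[\hat\lambda+m\hat\theta]\ne0=M[\hat\lambda].
\]
Each isotypic component of $\hat P_{\hat\lambda+m\hat\theta}$ is finitely generated over $\hat A_{\hat\lambda+m\hat\theta}$, so $M$ is admissible.

Apply Theorem~\ref{endo}. It gives $Q'$, $u$ and $b$ with $b[\lambda'+m\theta']\ne0=b[\lambda']$. Exactly one of the atoms involves the framing vertex. Call it $\infty$; then $u_\infty=1$ and $\theta'_j>0$ for $j\ne\infty$. There are only finitely many possible slices and triples $(Q',u,b)$, and they do not depend on $m$. As $m$ is large, $\Ch b$ therefore contains a $\theta'$-semistable point. Such a point is nilpotent, so its socle is $S_\infty$.

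We now check hypotheses (a) and (b) of Theorem~\ref{nonvan}. Let $\bar\beta_j=\sum_l(\beta_j)_l\sigma_l$ be the image in $Q^w$ of the dimension of the $j$-th atom. We claim that it is a root. For a basic atom it is some $\sigma_l$, or a multiple of an isotropic $\sigma_l$. Consider a reflection at $l$ as in Proposition~\ref{atoms}. If $\hat v_l\ge2$, it is the reflection in the real root $\sigma_l$. If $\hat v_l=1$, it adds $\sigma_l$ to a root that pairs negatively with it, and \eqref{sum} applies. This proves the claim.

If $u_j\ge2$, then $\beta_j$ is supported on loop-free vertices with $\hat v_l\ge2$, so $\bar\beta_j$ is real. Distinct factors of a product never share a vertex whose loops were deleted, so $(\bar\beta_j,\bar\beta_l)=(\beta_j,\beta_l)$ for $j\ne l$. Thus Lemma~\ref{transport} applies, with $\bar u=\bv$. It shows that roots below $u$ map to roots, and that $d(\alpha)=d_\lambda(\bar\alpha)$ when $\alpha_\infty=0$.

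If $u_j\ge2$, then $2\bar\beta_j\le v$ and $d_\lambda(\bar\beta_j)=\mu_j-1$ is an integer. Since $\lambda\notin\Sigma'$, we get (a). If $(\gamma,k)$ is as in (b), then $(\bar\gamma,k)$ is a wall and $d_\lambda(k\bar\gamma)=d(k\gamma)\in k\Z$. Since $\lambda\notin\Sigma$, we get (b). Theorem~\ref{nonvan} now gives $b[\lambda']\ne0$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{main}(1,2)}
Take $m\gg0$, and let $\mathcal P=\pi P_{\lambda+m\theta}$ be the projective generator from \eqref{sheaves}. By Proposition~\ref{key}, $\mathcal P\in\add\A_\lambda$. Suppose that $\A_\lambda$ has projective dimension $n>0$ in $\Coh\A_\lambda$. Since $n$ is finite, $\Ext^n(\A_\lambda,\mathcal P)\ne0$. But this group is a summand of a sum of copies of $H^n(X,\A_\lambda)=0$. So $\A_\lambda$ is projective, and hence a projective generator. This proves (1).

Now let $\bv$ be dominant. Then $A_\lambda=\Gamma(\A_\lambda)$ has finite global dimension, and $\pi$ is fully faithful on $\add P_\lambda$. We have $\pi P_\lambda\in\add\mathcal P$ and $P_{\lambda+m\theta}\in\add P_\lambda$. It follows that $\add P_\lambda=\add P_{\lambda+m\theta}$ for all $m\gg0$. The complement of $\Sigma\cup\Sigma'$ is stable under adding $\theta$, so the same holds with $\lambda+i\theta$ in place of $\lambda$. Hence all the shifts are strict.

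Therefore $B$ is a Morita $\Z$-algebra, and $A_\lambda\lmod\simeq B\lqgr$ by \cite[Lemma 5.5]{GS}. By \eqref{sheaves}, $\gr B$ is the $\Z$-algebra of the ring of semi-invariants that defines $X$. As $G/\C^\times$ acts freely on the semistable locus, $\gr B\lqgr\simeq\Coh X$. \qed

\subsection{Proof of Theorem~\ref{main}(3)}
We first note that $(\alpha,\bv-\alpha)<0$ for $0<\alpha\le v$. Indeed, put $x_i=\alpha_i/\bv_i$. Then
\[
-(\alpha,\bv-\alpha)=\sum_a\bv_{ta}\bv_{ha}(x_{ta}-x_{ha})^2-\sum_{i\in I}(\bv,e_i)\,v_ix_i(1-x_i),
\]
and the support of $\bv$ is connected.

Let $(\alpha,k)$ be a wall with $d_\lambda(k\alpha)\in k\Z_{<0}$. We normalise it and write $k\alpha=\kappa\sigma$, as follows.
\begin{itemize}
\item If $\alpha$ is real, take $k$ maximal. This only decreases the integer $d_\lambda(k\alpha)/k$. Put $\sigma=\alpha$ and $\kappa=k$.
\item If $\alpha$ is isotropic, let $\sigma$ be the indivisible root on its ray. Replace $\alpha$ by the least multiple $\kappa\sigma$ on which $d_\lambda$ is integral. This is still a wall, by \eqref{sum}.
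\item Otherwise, put $\sigma=\alpha$ and $\kappa=1$.
\end{itemize}
Let $H$ be the hyperplane through $\lambda$ parallel to $\alpha^\perp$, and take $\zeta\in\alpha^\perp$ general. By \cite[Theorem 1.2]{CB2}, there is a simple module $S$ of dimension $\sigma$ over the deformed preprojective algebra $\Pi^\zeta$. Let $x_0$ be the semisimplification of a stable $\Pi^\zeta$-module of dimension $\bv-\kappa\sigma$. We may assume that $S$ is not a summand of $x_0$. In the real case this follows from the maximality of $k$, and in the other cases we choose $S$ general.

The slice at $x=x_0\oplus S^\kappa$ is $R_S\times\Hom(\C^\kappa,U)\times R_0$. Here $R_0$ is the slice at $x_0$, and $R_S$ is $\mathfrak{sl}_\kappa$ in the isotropic case and zero otherwise. The space $U$ has dimension $-(\sigma,\bv-\kappa\sigma)$. This is positive, and in the real case it is at least $\kappa$. The slice parameter $\hat\lambda$ is constant along $H$, and
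\[
\hat\lambda_S-\tfrac12\dim U=d_\lambda(\kappa\sigma)/\kappa<0.
\]
This number is an integer, except in the isotropic case, where it has denominator $\kappa$.

Let $L$ be $\C$, or the corresponding basic atom on $\mathfrak{sl}_\kappa$, and put $N=L\boxtimes\C[\Hom(\C^\kappa,U)]$. The eigenvalues of $\Phi(1_\kappa)$ on $N$ are at least $\frac12\kappa\dim U$. So $N$ has no $GL_\kappa$-semi-invariants of weight $\hat\lambda_S$. For $m\gg0$, its semi-invariants of weight $\hat\lambda_S+m\hat\theta_S$ form a nonzero space $E$. In the isotropic case this uses the uniformity of $L$.

Let $M_0$ be the projective equivariant module on $R_0$ generated by $E^*$, twisted by the remaining coordinates of $\hat\lambda+m\hat\theta$. It is nonzero, because its microlocalization at a stable point is nonzero. Then $M=N\boxtimes M_0$ satisfies $M[\hat\lambda]=0\ne M[\hat\lambda+m\hat\theta]$. So $\hat J$ is a proper ideal.

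Consider the algebras $A_{\xi+m\theta}/J(\xi+m\theta,\xi)$ as a family over $\xi\in H$. This family is a Harish-Chandra bimodule. By \eqref{slices}, the support of its associated graded module contains $x$, and so maps onto $\alpha^\perp$. By \cite[Lemma 2.6]{Lo2}, the set of $\xi$ with nonzero fibre is closed and has asymptotic cone $\alpha^\perp$. It is therefore all of $H$. In particular $P_{\lambda+m\theta}\notin\add P_\lambda$, so one of the intermediate shifts is not strict. \qed

\subsection{Proof of Corollary~\ref{cor}}
The hypothesis makes $(\beta,1)$ a wall, so $\Sigma'\subseteq\Sigma$ and Theorem~\ref{main} applies. In case (b) there are no roots $\beta$ to consider. In case (c), every vector between $e_\infty$ and $\bv$ is the dimension of a module in which each $V_i$ embeds in its framing space, so it is a root by \eqref{roots}.

For (a), put $\nu_i=-(\bv,e_i)\ge0$ and $y=\bv-\beta$. Reflect $y$ repeatedly at vertices $l\in I$ with $(y,e_l)>0$. Since $|(\beta,e_l)|\le2$, there are two possibilities at each step. Either $\nu_l=0$ and the step replaces $\beta$ by $s_l\beta$, or $\nu_l=1$ and the step replaces $\beta$ by a multiple of $\delta$. In the second case the process stops.

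A step can produce a negative coordinate only if $y_l=1$ and $(y,e_l)=2$. Then $\nu_l=0$ and $\beta=k\delta-e_l$ for some $k\ge1$, and $z=v-k\delta\ge0$ vanishes at $l$. Since $\nu_i=w_i-(z,e_i)$, there is a vertex $i$ with $z_i=0$ and $\nu_i>0$. Namely, take a vertex adjacent to the support of $z$, or a framed vertex if $z=0$. No reflection has changed the $i$-th coordinate. So the original root had $\beta_i=v_i$, contrary to $2\beta\le v$.

The process therefore ends at a dominant vector $y\ge0$. A component of its support that avoided $\infty$ would have to be the whole extended Dynkin diagram, and that is attached to $\infty$. So the support is connected, and $y$ is a root by \cite[Proposition 11.2]{Ka}. Hence so is $\bv-\beta$. \qed

\section*{Index of Notation}

\noindent
$A_\lambda$, $B(\lambda',\lambda)$, $J(\lambda',\lambda)$, $P_\lambda$, $M[\lambda]$, $\Ch M$, \eqref{modules};\quad
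admissible, $\bar\mu$, \eqref{adm};\quad
atom, \eqref{atoms};\quad
$B$, $X$, $\bv$, dominant, strict, \eqref{setup};\quad
canonical module, $F_\bi$, $Q'$, \eqref{endo};\quad
$d_\lambda$, $\Sigma$, $\Sigma'$, wall, \eqref{sigma};\quad
$\Ind$, $\Res$, $M'*M''$, \eqref{indres};\quad
$\hat Q$, $\sigma_l$, \eqref{slices};\quad
remote, \eqref{induced};\quad
uniform, \eqref{reflect}.

\end{document}
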